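\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\D}{\mathbf{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vb}[1]{\langle #1\rangle}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\QC}{\widetilde{\mathrm{CC}}}
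\newcommand{\CHW}{\widetilde{\mathrm{CH}}}
\newcommand{\sS}{\mathrm{SS}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\End}{\mathrm{End}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dimtot}{dimtot}

\title{Characteristic cycles of motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every constructible motivic spectrum on a smooth variety over a perfect field a characteristic cycle whose multiplicities are quadratic forms. It satisfies the microlocal index formula in the Grothendieck--Witt ring, and it is compatible with proper direct image, transversal inverse image and external product. In positive characteristic its rank is Saito's characteristic cycle. The construction uses the kernel of the homogeneous Fourier transform and works in any topological weave.
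\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $F$ be a constructible complex on a smooth proper complex variety $X$ of dimension $n$. The index formula of Dubson and Kashiwara (see \cite[Ch.~IX]{KS}) expresses its Euler characteristic as an intersection number in the cotangent bundle:
\[
  \chi(X,F)=(\CC(F),T^*_XX).
\]
The characteristic cycle $\CC(F)$ is an $n$-cycle carried by the singular support of $F$. For \'etale sheaves in positive characteristic, Beilinson \cite{Bei} constructed the singular support and Saito \cite{Sai} the cycle, which then also measures wild ramification.

In this paper we develop this theory for \emph{motivic spectra}. By Morel's theorem the Euler characteristic is now an element of the Grothendieck--Witt ring of the base field, so the multiplicities of the cycle have to be quadratic forms.

\begin{thm*}
Let $k$ be a perfect field of exponential characteristic $p$, let $X$ be a smooth $k$-scheme of dimension $n$, and let $F\in\SH(X)[1/p]$ be constructible.
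\begin{enumerate}
\item $F$ has a singular support $\sS(F)\subseteq T^*X$, of dimension at most $n$.
\item There is a canonical Chow--Witt cycle
\[
  \QC(F)\in\CHW{}^n_{\sS(F)}(T^*X,\omega_X)[1/p].
\]
It is additive in $F$. It is compatible with arbitrary proper direct images, with external products, and with transversal inverse images of the expected dimension.
\item If $X$ is proper, then $\chi(R\Gamma(X,F))=\deg 0^*\QC(F)$ in $\GW(k)[1/p]$.
\item If $p>1$, then for every prime $\ell\ne p$ the rank of $\QC(F)$ is Saito's characteristic cycle of the mod $\ell$ \'etale realization of $F$.
\end{enumerate}
\end{thm*}

There is no tameness or projectivity hypothesis, and $2$ is not inverted unless $p=2$. Taking $F$ to be the constant sheaf of a locally closed subscheme, (iii) computes the compactly supported $\A^1$-Euler characteristic of that subscheme, however singular. One classical property does not survive the passage to motives. We give a motive with $\Z/2$-coefficients on $\A^2_{\mathbf C}$ whose singular support has a component of dimension one (Theorem~\ref{thm:impure}).

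The classical multiplicities are dimensions, or total dimensions, of vanishing cycles. We avoid vanishing cycles and use the kernel of Laumon's homogeneous Fourier transform \cite{Lau}, which is available in any topological weave \cite{Kha}. This is the sheaf $\J=j_*(\un)$, where $j:\Gm\to\A^1$. Suppose that a function $f$ on $X\times X$ vanishes on the diagonal and has normal derivative outside $\sS(F)$. Then $(\DD F\boxtimes F)\otimes f^*\J$ has no sections supported on the diagonal, and this trivializes the trace of $\id_F$. The functions with a given normal derivative form an affine space. By homotopy invariance, these trivializations assemble to a class on $T^*X$ supported on $\sS(F)$. The formula for inverse images then comes from the Fourier transform of the constant sheaf, and the formula for products from the relation $[t][-t]=0$ in Milnor--Witt K-theory.

For \'etale sheaves, Abe \cite{Abe} proved the direct image formula up to $p$-torsion. Saito, Xiong and Yang \cite{Sai2,SXY} recently showed that the $\mu\mathrm{hom}$ construction of \cite{KS} recovers the singular support and the class of the characteristic cycle. They record that Cisinski proposed a motivic theory in 2016--2018, that a notion of singular support for motives was constructed then, and that wild ramification was seen as an obstacle to going further. A weak singular support for \'etale motives appears in \cite{Pre}. We claim no priority for the definition of $\sS(F)$. Our proof of (i) is Beilinson's, modified for the lack of an orientation and of \'etale descent. The main results of this paper are (ii)--(iv).

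The closest earlier motivic results are due to Jin and Yang. They constructed a characteristic class on $X$ itself \cite{JY1}, and proved a quadratic Grothendieck--Ogg--Shafarevich formula after inverting $2$ or in odd dimension \cite{JY2}. The idea of localizing a trace on the locus where a function is not locally acyclic is due to Abbes--Saito \cite{AS} and Yang--Zhao \cite{YZ}. For a single function on $X$, our class is the image of the non-acyclicity class of \cite{YZ} under a retraction, and (iv) relies on the Milnor formula proved there.

\subsection*{Outline}
Section~\ref{sec:main} contains the definitions and statements. After some elementary estimates in Sect.~\ref{sec:easy}, we construct the singular support in Sect.~\ref{sec:ss}. The characteristic cycle and its formal properties are treated in Sect.~\ref{sec:cc}, and the properties that depend on computations with $\J$ in Sect.~\ref{sec:fourier}. The comparison with Saito's cycle is in Sect.~\ref{sec:saito} and the counterexample in Sect.~\ref{sec:impure}. Appendix~\ref{app:ula} recalls local acyclicity, and Appendix~\ref{app:j} contains the computations with $\J$.

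\subsection*{Conventions and notation}
We fix a perfect field $k$ of exponential characteristic $p$. Schemes are separated and of finite type over $k$. We fix a topological weave $\D$ \cite{Wea}, that is, a six functor formalism with localization and homotopy invariance, whose values are presentable and stable.

The Thom twist by a vector bundle $E$ is $\vb{E}$, and $\vb{1}=(1)[2]$. For $a:X\to\Spec k$ we put $R\Gamma(X,-)=a_*$, $K_X=a^!\un$ and $\DD F=\uHom(F,K_X)$. If $X$ is smooth, then $K_X=\un\vb{TX}$. For a dualizable $L\in\D(X)$, the trace of its identity is $\chi(L)\in\End(\un_X)$.

Objects on a closed subscheme $Z\subseteq Y$ are identified with their direct images, and $H^0_Z(Y,A)=\Hom(\un_Z,A)$. We often omit $*$-inverse images from the notation. ``ULA'' means universally locally acyclic; the properties (U1)--(U5) that we use are listed in Appendix~\ref{app:ula}.

We also fix thick subcategories of \emph{constructible} objects. They are required to contain the Thom twists, to be stable under $\otimes$, $f^*$ and $f_!$, and to satisfy:
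\begin{enumerate}[label=\textup{(C\arabic*)}]
\item every constructible object is ULA over $k$;
\item every constructible object is dualizable on a dense open subscheme.
\end{enumerate}
The main example is that of the compact objects of $\SH[1/p]$. They are generated by Tate twists of proper direct images of $\un$ from smooth schemes \cite[Prop.~3.1.3]{EK}, which gives (C1). Over any field they are dualizable \cite[Thm.~3.2.1]{EK}, which gives (C2) by continuity. The same then holds for modules over a commutative motivic ring spectrum, such as Voevodsky motives with $p$ inverted. Constructible \'etale complexes of finite Tor-dimension over $\Z/\ell^m$ are another example.

\section{Definitions and properties}\label{sec:main}

Throughout, $X$ is smooth of dimension $n$ and $C\subseteq T^*X$ is a closed conical subset.

\subsection{Singular support}
The following definitions are those of \cite{Bei}. A \emph{test pair} is a diagram $X\xleftarrow{h}W\xrightarrow{g}T$ of smooth schemes. It is \emph{$C$-transversal} at a geometric point $w$ if
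\[
  \xi\in C_{h(w)},\quad \zeta\in T^*_{g(w)}T,\quad dh^*\xi=dg^*\zeta
  \qquad\Longrightarrow\qquad \xi=0,\ \zeta=0 .
\]
This is an open condition on $w$. We say that $F\in\D(X)$ is \emph{micro-supported on $C$} if $h^*F$ is ULA for $g$ whenever $(h,g)$ is $C$-transversal at every point.

For $h:X\to Y$ with $Y$ smooth, put $h_\circ C=\{(h(x),\zeta):dh^*\zeta\in C_x\}\subseteq T^*Y$. It is closed if $h$ is proper. A morphism $h:W\to X$ from a smooth scheme is \emph{$C$-transversal} if $(h,W\to\Spec k)$ is. In that case $dh^*:W\times_XC\to T^*W$ is finite, and its image is denoted $h^\circ C$.

\begin{thm}\label{thm:ss}
For every constructible $F\in\D(X)$ there is a smallest closed conical subset $\sS(F)\subseteq T^*X$ on which $F$ is micro-supported. Its dimension is at most $n$.
\end{thm}

See Sect.~\ref{sec:ss}.

\begin{thm}\label{thm:impure}
Let $k=\mathbf C$ and let $\D$ be the weave of Voevodsky motives with $\Z/2$-coefficients. There is a constructible $F\in\D(\A^2)$ such that $\sS(F)$ has an irreducible component of dimension one. In particular $\sS(F)$ is not involutive.
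\end{thm}

See Sect.~\ref{sec:impure}. We do not know whether this can happen for constructible objects of $\SH[1/p]$, or for motives with rational coefficients.

\subsection{The microlocal class}\label{ssec:def}
Let $\J=j_*\un\in\D(\A^1)$, with unit $\eta:\un\to\J$, and write $\J_f=f^*\J$ for a function $f$. The stalk of $\J$ at $0$ is $R\Gamma(\Gm,\un)$. Evaluation at $1\in\Gm$ therefore gives a morphism $\rho:\J\to\un_{\{0\}}$, and $\rho\eta$ is the restriction map (Appendix~\ref{app:j}).

\begin{defn}
A \emph{phase} $(U,f)$ on $X$ consists of a smooth morphism $u=(u_1,u_2):U\to X\times X$ and a function $f$ on $U$ that vanishes on the preimage $\Delta_U$ of the diagonal. We write $s:\Delta_U\to U$ for the inclusion. Along $\Delta_U$ we have $df=du^*(-\xi_f,\xi_f)$ for a unique morphism $\xi_f:\Delta_U\to T^*X$ over $X$.
\end{defn}

Let $F\in\D(X)$ be ULA over $k$ and micro-supported on $C$. Given a phase, put
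\[
  G=u^*(\DD F\boxtimes F),\qquad P=G\otimes\J_f,\qquad Z=\xi_f^{-1}(C).
\]
The coevaluation and evaluation of $F$ give morphisms on $U$
\[
  \un_{\Delta_U}\xrightarrow{\ \alpha=\coev\otimes\eta\ }P\xrightarrow{\ \beta=\ev\otimes\rho\ }K_X|_{\Delta_U}.
\]
Finally, put $\LL_C(X)=H^0_C(T^*X,K_X)$.

\begin{thm}\label{thm:cc}
For every phase, $\alpha$ factors uniquely as $\un_{\Delta_U}\to\un_Z\xrightarrow{\tilde\alpha}P$. Put $c(U,f)=\beta\tilde\alpha\in H^0_Z(\Delta_U,K_X)$. There is a unique class
\[
  \CC(F)\in\LL_C(X)
\]
such that $\xi_f^*\CC(F)=c(U,f)$ for all phases. It is compatible with enlarging $C$.
\end{thm}

See Subsect.~\ref{ssec:exist}.

\subsection{Functoriality}
For a proper morphism $h:X\to Y$ of smooth schemes, define $h_*:\LL_C(X)\to\LL_{h_\circ C}(Y)$ as follows. First pull back along $dh^*:X\times_YT^*Y\to T^*X$. Then push forward to $T^*Y$, using the trace $h_*K_X\to K_Y$.

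\begin{thm}\label{thm:fun}
Let $F\in\D(X)$ be constructible and micro-supported on $C$.
\begin{enumerate}
\item\label{it:nat} $\CC(F)$ commutes with \'etale inverse image and with morphisms of weaves.
\item\label{it:add} If $F'\to F\to F''$ is an exact triangle of constructible objects micro-supported on $C$, then $\CC(F)=\CC(F')+\CC(F'')$.
\item\label{it:dual} If $L$ is dualizable, then $\CC(F\otimes L)=\chi(L)\cdot\CC(F)$.
\item\label{it:push} If $h:X\to Y$ is proper and $Y$ is smooth, then $h_*F$ is micro-supported on $h_\circ C$ and $\CC(h_*F)=h_*\CC(F)$.
\item\label{it:prod} If $F'\in\D(X')$ is constructible and micro-supported on $C'$, then $F\boxtimes F'$ is micro-supported on $C\times C'$ and $\CC(F\boxtimes F')=\CC(F)\times\CC(F')$.
\item\label{it:unit} The class $\CC(\un_X)\in\LL_{T^*_XX}(X)=\Hom(\un\vb{T^*X},\un\vb{TX})$ is an isomorphism.
\end{enumerate}
\end{thm}

See Sect.~\ref{sec:cc} for (i)--(iv) and Sect.~\ref{sec:fourier} for (v) and (vi).

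By \ref{it:unit} and Poincar\'e duality for $T^*X\to X$, the group $\LL_C(X)$ is identified with the relative Borel--Moore group $H_0^{\mathrm{BM}}(C/X)=\Hom(\un_C,\pi^!\un_X)$, where $\pi:C\to X$. Under this identification $\CC(\un_X)$ is the class of the zero section. For a $C$-transversal $h:W\to X$, base change and finite direct image give
\[
  h^!:\LL_C(X)\simeq H_0^{\mathrm{BM}}(C/X)\to H_0^{\mathrm{BM}}(W\times_XC/W)\to H_0^{\mathrm{BM}}(h^\circ C/W)\simeq\LL_{h^\circ C}(W).
\]
This is functorial in $h$, and $h^!\CC(\un_X)=\CC(\un_W)$.

\begin{thm}\label{thm:pull}
Let $F$ be constructible and micro-supported on $C$, and let $h:W\to X$ be $C$-transversal. Then $h^*F$ is micro-supported on $h^\circ C$, and the classes $\CC(h^*F)$ and $h^!\CC(F)$ agree Zariski-locally on $W$.
\end{thm}

See Subsect.~\ref{ssec:pull}.

\subsection{The quadratic characteristic cycle}
For the rest of this section, $\D=\SH[1/p]$. The zeroth homotopy module of the sphere is Milnor--Witt K-theory, and it represents twisted Chow--Witt groups with supports (\cite{Mor}, \cite[\S4.4]{DJK}). Its unit therefore gives a map
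\[
  \LL_C(X)\to\CHW{}^n_C(T^*X,\omega_X)[1/p].
\]
The operations above make sense with these coefficients, and this map commutes with them.

\begin{defn}
The \emph{quadratic characteristic cycle} $\QC(F)$ of a constructible $F$ is the image of $\CC(F)$, for $C=\sS(F)$.
\end{defn}

Since $\sS(F)$ has codimension at least $n$, no rational equivalence intervenes, and $\QC(F)$ is an actual cycle $\sum_a q_a[C_a]$. Here $C_a$ runs over the $n$-dimensional components of $\sS(F)$. The multiplicity $q_a$ lies in $\GW(k(C_a))[1/p]$, twisted by $\omega_X$ and by the determinant of the normal bundle, and the residues of the $q_a$ cancel in codimension one.

The formulas of Theorem~\ref{thm:fun} hold for $\QC$. Equality of cycles is a local question, so Theorem~\ref{thm:pull} gives
\[
  \QC(h^*F)=h^!\QC(F)\qquad\text{whenever }\dim h^\circ C\le\dim W .
\]

\begin{exam}
Let $p\neq2$ and $F=h_*\un$, where $h:\A^1\to\A^1$ is $y=t^2$. Write covectors as $\theta\,dy$, so that $dh^*$ is $(t,\theta)\mapsto 2t\theta\,dt$. By Theorem~\ref{thm:fun}, up to constant units, the multiplicity of $\{\theta=0\}$ is the trace form $\vb{2}+\vb{2y}$ and the multiplicity of $\{y=0\}$ is the form $\vb{2\theta}$. Both are ramified at the origin. Thus the multiplicities need not be constant, and a single component need not be a Chow--Witt cycle by itself.
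\end{exam}

\begin{thm}\label{thm:saito}
Assume $p>1$ and let $\ell\ne p$ be a prime. Over $\bar k$, the cycle $\sum_a\rk(q_a)[C_a]$ is Saito's characteristic cycle of the \'etale realization of $F$ with $\Z/\ell$-coefficients. In particular the latter does not depend on $\ell$. If $p$ is odd, then $\QC(F)$ is a Chow--Witt cycle without denominators.
\end{thm}

See Sect.~\ref{sec:saito}.

\subsection{The index formula}

\begin{cor}\label{cor:index}
If $X$ is proper and $F$ is constructible, then
\[
  \chi(R\Gamma(X,F))=\deg 0^*\QC(F)\quad\text{in }\GW(k)[1/p],
\]
where $0:X\to T^*X$ is the zero section.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:fun}\ref{it:push} to $X\to\Spec k$. On $\Spec k$, the phase $f=0$ shows that $\CC=\chi$. The unit of Milnor--Witt K-theory induces Morel's isomorphism $\End(\un_k)\simeq\GW(k)[1/p]$.
\end{proof}

\begin{cor}\label{cor:gos}
In the same situation, let $S\subseteq X$ be a finite set of closed points, and let $\omega$ be a $1$-form on $X\smallsetminus S$ whose graph does not meet $\sS(F)$. Then
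\[
  \chi(R\Gamma(X,F))=\sum_{x\in S}\mathrm{Tr}_{k(x)/k}\,\varepsilon_x(F,\omega)
\]
for canonical elements $\varepsilon_x(F,\omega)\in\GW(k(x))[1/p]$. Each depends only on the restriction of $(F,\omega)$ to a Nisnevich neighbourhood of $x$.
\end{cor}

\begin{proof}
Let $C=\sS(F)$, let $\pi^\circ:T^*X\smallsetminus C\to X$ be the projection, and let $j:X\smallsetminus S\to X$ be the inclusion. By homotopy invariance, $\LL_C(X)$ is $H^0$ of the fibre of $K_X\to\pi^\circ_*\pi^{\circ*}K_X$. Restriction along $\omega$ maps this fibre to the fibre of $K_X\to j_*j^*K_X$. We obtain a map
\[
  \LL_C(X)\to H^0_S(X,K_X)=\textstyle\bigoplus_{x\in S}\GW(k(x))[1/p],
\]
compatible with \'etale restriction and with forgetting supports. Let $(\varepsilon_x)$ be the image of $\CC(F)$. On the summand at $x$ the degree is the transfer $\mathrm{Tr}_{k(x)/k}$ \cite{Hoy}. Now apply Corollary~\ref{cor:index}.
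\end{proof}

If $X$ is a connected curve, Theorem~\ref{thm:ss} shows that every nonzero rational $1$-form satisfies the hypothesis for some $S$. Corollary~\ref{cor:gos} is then a quadratic Grothendieck--Ogg--Shafarevich formula for arbitrary $F$.

\section{Easy estimates}\label{sec:easy}

By (U1) and (U3), the objects micro-supported on $C$ form a thick subcategory, stable under tensoring with dualizable objects, and the condition is Zariski-local on $X$. An object is micro-supported on the zero section if and only if it is dualizable: use (U2) in one direction and the pair $(\id,\id)$ in the other.

\begin{lem}\label{lem:easy}
Let $F$ be micro-supported on $C$.
\begin{enumerate}
\item\label{it:base} $F$ vanishes outside the image of $C$ in $X$.
\item\label{it:inv} If $h:W\to X$ is $C$-transversal, then $h^*F$ is micro-supported on $h^\circ C$.
\item\label{it:box} If $X'$ is smooth and $F'\in\D(X')$ is ULA over $k$, then $F'\boxtimes F$ is micro-supported on $T^*X'\times C$.
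\item\label{it:dir} Let $h:X\to Y$ be a morphism of smooth schemes. Let $Y\leftarrow W\to T$ be transversal to a closed conical subset containing $h_\circ C$. Then $F|_{X\times_YW}$ is ULA over $T$. If $h$ is proper, then $h_*F$ is micro-supported on $h_\circ C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Where $C$ is empty, $F$ is ULA for the zero function. Then $F\otimes0^*\J=0$ by (U4), and $\un$ is a retract of $0^*\J$.

(ii) If $(h',g)$ is $h^\circ C$-transversal, then $(hh',g)$ is $C$-transversal.

(iii) If $((h',h),g)$ is transversal to $T^*X'\times C$, then $(h,(h',g))$ is $C$-transversal. So $h^*F$ is ULA over $X'\times T$. Since $F'\boxtimes\un$ is ULA over $T$, we conclude by (U2).

(iv) Write $(e,g)$ for the pair. By (i) it is enough to work near a point $(x,w)$ with $C_x\neq\varnothing$. A covector $\nu$ on $Y$ killed by $dh^*$ lies in $h_\circ C$, so it is zero if it is also killed by $de^*$. Hence $X\times_YW$ is smooth at $(x,w)$, with cotangent space the cokernel of $(dh^*,-de^*)$. Suppose that $\xi\in C_x$ and $\zeta\in T^*T$ have the same image in this space. Then $\xi=dh^*\nu$ and $dg^*\zeta=de^*\nu$ for some $\nu$. As $\nu\in h_\circ C$, we get $\nu=0$, $\zeta=0$ and $\xi=0$. So $X\leftarrow X\times_YW\to T$ is $C$-transversal at $(x,w)$. The last claim follows by proper base change and (U3).
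\end{proof}

\section{Proof of Theorem~\ref{thm:ss}}\label{sec:ss}

We follow \cite[\S\S2--4]{Bei}. All objects in this section are constructible.

\subsection{Projective space}
Let $\P$ be the space of lines in a vector space $V$ of dimension at least two. Let $Q\subseteq\P\times\P^\vee$ be the incidence variety, with projections $a$ and $b$. The conormal line of $Q$ at a point projects to a line in $T^*\P$ and to a line in $T^*\P^\vee$. This identifies $Q$ with both projectivized cotangent bundles. For closed $E\subseteq Q$, let $C(E)\subseteq T^*\P$ and $C^\vee(E)\subseteq T^*\P^\vee$ be the corresponding cones, including the zero sections.

Put $R=b_*a^*$ and $R^\vee=a_*b^*$. For $F\in\D(\P)$, let $E(F)\subseteq Q$ be the complement of the largest open subset on which $a^*F$ is ULA for $b$. Define $E(-)$ symmetrically for objects on $\P^\vee$.

\begin{lem}\label{lem:radon}
Let $F\in\D(\P)$ and let $E\subseteq Q$ be closed.
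\begin{enumerate}
\item If $F$ is micro-supported on $C(E)$, then $E(F)\subseteq E$.
\item $RF$ is micro-supported on $C^\vee(E(F))$.
\item $F$ is micro-supported on $C(E)$ if and only if $R^\vee RF$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The pair $(a,b)$ is $C(E)$-transversal outside $E$.

(ii) Let $\P^\vee\xleftarrow{h}W\xrightarrow{g}T$ be $C^\vee(E(F))$-transversal. In particular $g$ is smooth. By (U3) it suffices to show that $F|_{Q_W}$ is ULA over $T$, where $Q_W=Q\times_{\P^\vee}W$. Away from $E(F)$ it is ULA over $W$, hence over $T$.

Consider a point over $E(F)$, and let $(\xi,\xi^\vee)$ span the conormal line of $Q$ there. The conormal line of $Q_W\subseteq\P\times W$ is spanned by $(\xi,dh^*\xi^\vee)$. By transversality, $dh^*\xi^\vee$ is not in the image of $dg^*$. So $Q_W\to\P\times T$ is smooth at this point, and we conclude by (C1) and (U2).

(iii) This is the projective form of the involutivity of the homogeneous Fourier transform. The kernel of $R^\vee R$ is the direct image of $\un$ from $I=\{(x,H,y):x,y\in H\}$ to $\P\times\P$. The scheme $I$ is closed in $I_1=\{(x,H,y):x\in H\}$, which is smooth and proper over $\P\times\P$. The complement $I_1\smallsetminus I$ lies over the complement of the diagonal. There it is a torsor under the kernel of the surjection $\uHom(V/L_x,L_y)\to\mathcal O$, where $L_x,L_y$ are the tautological lines. Its $!$-direct image is thus the extension by zero of the restriction of
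\[
  \mathcal T=\un\vb{1}\vb{-\uHom(V/L_x,L_y)},
\]
which is an invertible object on all of $\P\times\P$. Hence the kernel is obtained from a shift of $\mathcal T|_\Delta$ by taking cones with dualizable objects. A dualizable kernel transforms $F$ into a dualizable object, by (C1), (U1) and (U3). So $R^\vee RF$ and an invertible twist of $F$ differ by cones with dualizable objects.
\end{proof}

\begin{prop}\label{prop:proj}
For $F\in\D(\P)$, the singular support exists and its projectivization is $E(F)$. The subset $b(E(F))$ is not dense in $\P^\vee$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:radon} on both $\P$ and $\P^\vee$. By (ii) and (i), $E(RF)\subseteq E(F)$. By (ii) and (iii), $F$ is micro-supported on $C(E(RF))$. By (i), it follows that $E(F)=E(RF)$. So $F$ is micro-supported on the part of $C(E(F))$ lying over the closed support of $F$. This subset is the smallest possible, by (i) and Lemma~\ref{lem:easy}\ref{it:base}.

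By (C2), $RF$ is dualizable on a dense open subset of $\P^\vee$. As $a$ is smooth, $E(RF)$ does not meet the preimage of this subset.
\end{proof}

\subsection{Existence}
Let $X_0\subseteq X$ be open. If $F|_{X_0}$ is micro-supported on $C_0$, then $F$ is micro-supported on $C_0\cup T^*X|_{X\smallsetminus X_0}$. Indeed, over $X\smallsetminus X_0$ transversality means that $(h,g):W\to X\times T$ is smooth, and (C1) applies. So the singular support, when it exists, commutes with restriction to open subsets, and its existence is a local question.

We may therefore assume that there is a closed immersion $i:X\to\A^N$. Then $\widetilde C=\sS(i_*F)$ exists, by Proposition~\ref{prop:proj} applied to the extension by zero.

\begin{lem}\label{lem:split}
Let $\sigma$ be a linear section of $T^*\A^N|_X\to T^*X$ over an open subset $X_0\subseteq X$. Then $\sS(F|_{X_0})$ exists and equals $\sigma^{-1}(\widetilde C)$.
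\end{lem}

\begin{proof}
Replace $\A^N$ by an open subset $M$ with $M\cap X=X_0$, and $X$ by $X_0$. If $F$ is micro-supported on $C$, then $\widetilde C\subseteq i_\circ C$ by Lemma~\ref{lem:easy}\ref{it:dir}, so $\sigma^{-1}(\widetilde C)\subseteq C$. It remains to show that $F$ is micro-supported on $\sigma^{-1}(\widetilde C)$, which is a local question.

Choose \'etale coordinates on $X$ and extend them to $t:M\to\A^n$. After adding elements of the ideal of $X$, we may assume that the $dt_j$ lie in the image of $\sigma$ along $X$. Let $M'$ be the complement in $M\times_{\A^n}X$ of the off-diagonal part of $X\times_{\A^n}X$. Then $M'\to M$ is \'etale and is an isomorphism over $X$. The projection $M'\to X$ is a retraction with codifferential $\sigma$. We shrink $M'$ around $X$ so that it is smooth.

Let $(h,g)$ be transversal to $\sigma^{-1}(\widetilde C)$, and put $W'=W\times_XM'$. The preimage of $X\subseteq M$ in $W'$ is $W$. With $N^*$ the conormal bundle of $X$, we have $T^*W'|_W=T^*W\oplus N^*$ and $T^*M|_X=\sigma(T^*X)\oplus N^*$. Covectors from $T$ have no $N^*$-component. It follows that $M\leftarrow W'\to T$ is $\widetilde C$-transversal. So the direct image of $h^*F$ under the closed immersion $W\to W'$ is ULA over $T$. By (U3), so is $h^*F$.
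\end{proof}

\subsection{Dimension}
Let $X$ be closed in an affine space, and let $L\subseteq\mathcal O(X)$ be the space of restrictions of polynomials of degree at most three. Then $L$ surjects onto the $1$-jets at any two distinct geometric points simultaneously. Use $L$ to embed $X$ in $\A^N\subseteq\P$, so that the hyperplanes of $\P$ are the lines in $L$.

Suppose that $\sS(F)$ has a component $C_1$ of dimension greater than $n$. Its generic point $\xi$ is a nonzero covector over a non-closed point $x$. Since $k(x)$ is infinite, the sections $\sigma$ defined over $k(x)$ are Zariski dense among all linear sections at $x$. Hence the covectors $\sigma(\xi)$ are dense in the fibre of $T^*\A^N|_X\to T^*X$ over $\xi$. Each such $\sigma$ extends to a neighbourhood of $x$. So Lemma~\ref{lem:split} gives $i_\circ C_1\subseteq\widetilde C$. Put
\[
  B=\{(y,\varphi)\in X\times L:\varphi(y)=0,\ d\varphi(y)\in C_1\}.
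\]
By Proposition~\ref{prop:proj}, the image of $B\to L$ has some dimension $d<\dim L$.

Now $B$ is a vector bundle over $C_1$ of rank $\dim L-n-1$, so $\dim B\ge\dim L$. The generic fibre of $B$ over its image therefore has dimension $\dim B-d>0$. Hence the complement of the diagonal in $B\times_LB$ has dimension at least $2\dim B-d$. By the choice of $L$, this complement is a vector bundle of rank $\dim L-2n-2$, or a torsor under one, over an open subset of $C_1\times C_1$. So it has dimension $2\dim B-\dim L$. This contradicts $d<\dim L$. (The same proviso applies to $B$, whose fibres over $C_1$ are affine spaces; only irreducibility and dimensions are used.)\qed

\section{Construction and formal properties}\label{sec:cc}

In this section we assume only that $F$ is ULA over $k$ and micro-supported on $C$.

\subsection{Proof of Theorem~\ref{thm:cc}}\label{ssec:exist}

\begin{lem}\label{lem:supp}
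For every phase, $G$ is ULA for $f$ on a neighbourhood of $\Delta_U\smallsetminus Z$. The object $s^!P$ vanishes outside $Z$, and $\Hom(\un_Z,P)\to\Hom(\un_{\Delta_U},P)$ is bijective.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:easy}\ref{it:box}, $\DD F\boxtimes F$ is micro-supported on $T^*X\times C$. At a point of $\Delta_U\smallsetminus Z$, suppose that $du^*(\xi',\xi)=\lambda\,df$ with $\xi\in C$. As $u$ is smooth, $(\xi',\xi)=\lambda(-\xi_f,\xi_f)$. As $\xi_f\notin C$, we get $\lambda=0$. So $(u,f)$ is transversal there, which proves the first claim. The second follows from (U4), because $f$ vanishes on $\Delta_U$. The third follows by localization.
\end{proof}

Thus $c(U,f)$ is defined. A \emph{morphism of phases} is a morphism $v:U'\to U$ over $X\times X$ with $f'=fv$. It pulls back $\Delta_U$, $\xi_f$, $Z$, $P$, $\alpha$ and $\beta$ to their primed versions. By uniqueness it also pulls back $\tilde\alpha$. Hence
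\begin{equation}\label{eq:mor}
  v^*c(U,f)=c(U',f').
\end{equation}

Call a phase \emph{universal} if $\xi_f$ is a composite of torsors under vector bundles. Then $\xi_f$ and all its base changes induce bijections on cohomology with supports.

Universal phases exist. By the Jouanolou--Thomason lemma \cite[Prop.~4.4]{Wei}, there is a vector bundle torsor $Y\to X\times X$ with $Y$ affine. Let $f_1,\dots,f_m$ generate the ideal of $\Delta_Y$. Put $U=Y\times\A^m$ and $f=\sum t_if_i$. Then $\xi_f$ is the composite
\[
  \Delta_Y\times\A^m\to\Delta_Y\times_XT^*X\to T^*X
\]
of a surjection of vector bundles and a vector bundle torsor.

Choose a universal phase $(U_0,f_0)$ and define $\CC(F)$ by $\xi_{f_0}^*\CC(F)=c(U_0,f_0)$. Let $(U_1,f_1)$ be any phase, and consider the phase
\[
  U=(U_0\times_{X\times X}U_1)\times\A^1,\qquad f=(1-t)f_0+tf_1 .
\]
Put $B=\Delta_{U_0}\times_{T^*X}\Delta_{U_1}$. On $B\times\A^1\subseteq\Delta_U$ the morphism $\xi_f$ is independent of $t$. So the restriction of $c(U,f)$ to $B\times\A^1$ has support in a subset of the form $Z_B\times\A^1$. By homotopy invariance its restrictions to $t=0$ and $t=1$ agree. By \eqref{eq:mor}, they are the inverse images on $B$ of $c(U_0,f_0)$ and $c(U_1,f_1)$. Since $B\to\Delta_{U_1}$ is a base change of $\xi_{f_0}$, we get $c(U_1,f_1)=\xi_{f_1}^*\CC(F)$. Compatibility with enlarging $C$ follows from the uniqueness of $\tilde\alpha$.\qed

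\subsection{Naturality}
We prove Theorem~\ref{thm:fun}\ref{it:nat} and \ref{it:dual}.

Let $X'\to X$ be \'etale. Take a universal phase on $X'$ and remove from it the preimage of the closed subset $(X'\times_XX')\smallsetminus\Delta_{X'}$. The result is a universal phase on $X'$ and also a phase on $X$. It has the same $P$, $\alpha$ and $\beta$ for $F|_{X'}$ as for $F$. This gives the \'etale compatibility.

A morphism of weaves $\Theta$ preserves ULA objects, hence micro-support conditions, and it preserves $\coev$ and $\ev$. The canonical morphism $\Theta(\J)\to\J$ is compatible with $\eta$ and $\rho$. By uniqueness it carries $\Theta(\tilde\alpha)$ to the $\tilde\alpha$ of $\Theta(F)$. So $\Theta(\CC(F))=\CC(\Theta(F))$.

Replacing $F$ by $F\otimes L$ tensors $P$ with $L^\vee\boxtimes L$. It tensors $\alpha$, and hence $\tilde\alpha$, with the coevaluation of $L$, and it tensors $\beta$ with the evaluation of $L$. So the class is multiplied by $\chi(L)$.

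\subsection{Additivity}
We prove Theorem~\ref{thm:fun}\ref{it:add}. If $F=F'\oplus F''$, then $P$ is a sum of four terms. The morphisms $\alpha$ and $\beta$ involve only the two diagonal ones, so the claim is clear.

In general we use filtered objects, a well-known route to the additivity of traces \cite{May}. Tensoring $\D$ with filtered spectra gives a topological weave $\D^{\mathrm{fil}}$. There are morphisms of weaves
\[
  \iota:\D\to\D^{\mathrm{fil}},\qquad \mathrm{colim},\ \mathrm{gr}:\D^{\mathrm{fil}}\to\D,
\]
where $\mathrm{gr}$ is the total associated graded. The first is fully faithful, and the other two are left inverse to it. So the group $\LL_C(X)$ is the same for both weaves, and $\mathrm{colim}$ and $\mathrm{gr}$ induce the identity on it.

The two-step filtration $F_\bullet=(F'\to F)$ is an extension of an invertible twist of $\iota F''$ by $\iota F'$. It is therefore ULA over $k$ and micro-supported on $C$. By naturality,
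\[
  \CC(F)=\CC(F_\bullet)=\CC(F'\oplus F'').
\]

\subsection{Direct image}
We prove Theorem~\ref{thm:fun}\ref{it:push}. The first claim is Lemma~\ref{lem:easy}\ref{it:dir}. Let $(U,f)$ be a universal phase on $Y$, with data $(P,\alpha,\beta,Z)$ for $h_*F$. Its base change along $h\times h$ is a phase $(U',f')$ on $X$, with data $(P',\alpha',\beta',Z')$ for $F$. Let $H:U'\to U$ be the projection, which is proper.

We have $\Delta_{U'}=X\times_Y\Delta_U$ and $\xi_{f'}=dh^*\circ\xi_f$, so $H(Z')=Z$. By the K\"unneth, base change and projection formulas, $P\simeq H_*P'$. By (U5), $\alpha$ is the composite $\un_{\Delta_U}\to H_*\un_{\Delta_{U'}}\to H_*P'$, and $\beta$ is $H_*\beta'$ followed by the trace. By the uniqueness of $\tilde\alpha$, the class $c(U,f)$ is the composite
\[
  \un_Z\to H_*\un_{Z'}\xrightarrow{H_*c(U',f')}H_*(K_X|_{\Delta_{U'}})\to K_Y|_{\Delta_U}.
\]
By proper base change this is $\xi_f^*h_*\CC(F)$.

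\section{Products, the constant sheaf, and inverse images}\label{sec:fourier}

\subsection{Proof of Theorem~\ref{thm:fun}\ref{it:prod}}
By Lemma~\ref{lem:easy}\ref{it:box}, $F\boxtimes F'$ is micro-supported on $C\times T^*X'$ and on $T^*X\times C'$. By Theorem~\ref{thm:ss} it is micro-supported on their intersection.

Let $(U,f)$ and $(U',f')$ be universal phases on $X$ and $X'$. Then $(U\times U',f+f')$ is a universal phase on $X\times X'$, with object $P''=(G\boxtimes G')\otimes\J_{f+f'}$. In the notation of Lemma~\ref{lem:sum} we have morphisms
\[
  P\boxtimes P'\xrightarrow{\ \tau\boxtimes\tau\ }N:=(G\otimes\J^+_f)\boxtimes(G'\otimes\J^+_{f'})\xleftarrow{\ m\ }P''.
\]
That lemma shows that $\alpha\boxtimes\alpha'$ and $\alpha''$ have the same composite to $N$. It also shows that $\beta\boxtimes\beta'$ and $\beta''$ are both induced by the morphism $(\ev\otimes\partial)\boxtimes(\ev\otimes\partial)$ out of $N$.

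It is thus enough to show that a morphism $\un_{\Delta_U\times\Delta_{U'}}\to N$ factors in at most one way through $\un_{Z\times Z'}$. For this we check that $(s\times s')^!N$ vanishes outside $Z\times Z'$. Near $(\Delta_U\smallsetminus Z)\times U'$, the object $G\boxtimes\un$ is ULA over $\A^1\times U'$ by Lemma~\ref{lem:supp}. The object $\J^+\boxtimes(G'\otimes\J^+_{f'})$ is a $*$-direct image from $\Gm\times U'$. So (U4) gives the vanishing over $(\Delta_U\smallsetminus Z)\times\Delta_{U'}$. The other factor is symmetric.\qed

\subsection{Proof of Theorem~\ref{thm:fun}\ref{it:unit}}
By \'etale compatibility we may assume that $X=V$ is a vector space. Take the phase
\[
  U=X\times V\times V^\vee,\qquad u(x,v,\xi)=(x,x+v),\qquad f=\xi(v).
\]
Then $\Delta_U=T^*X$ and $\xi_f=\id$. We have $G=K_X|_U$, and $\coev$ identifies $s^!G$ with $\un$. Let $q:U\to\Delta_U$ be the projection and $z:X\to\Delta_U$ the zero section. Let $z':\{\xi=0\}\to U$ and $q':\{\xi=0\}\to X$ be their base changes.

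Both $G$ and $P$ are equivariant for scaling $v$. On them the contraction lemma \cite[App.~A]{Kha} gives $s^!\simeq q_!$ and $q_*\simeq s^*$. In particular $s^!P$ is, up to a twist, the homogeneous Fourier transform of the constant sheaf, computed without passing to the quotient by $\Gm$.

Put $\E=0^*\J$. Since $s^!P$ is supported on the zero section, $z^*s^!P\simeq z^!s^!P$. The class $\CC(\un_X)$ is the composite
\[
  \un\to\E\xrightarrow{(1)}z^*s^!P\simeq z^!s^!P\xrightarrow{(2)}z^!s^*P\simeq z^!K_X\otimes\E\xrightarrow{\id\otimes r}z^!K_X,
\]
where $r:\E\to\un$ is evaluation at $1$, and (1) is induced by $s^!G\otimes s^*\J_f\to s^!P$.

The morphism (1) is invertible. Indeed $\J_f$ is constant with value $\E$ on $\{\xi=0\}$, so $z^*q_!P\simeq z^*q_!G\otimes\E$ by base change.

The morphism (2) is also invertible. Its target is $z^!q_*P\simeq q'_*z'^!P$, and it is the natural map from the sections of $z'^!P$ supported on $\{v=0\}$. Where $v\ne0$ the function $f$ is smooth, so $z'^!P$ vanishes there by (U4).

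Finally, $P$ is a module over the commutative algebra $\J_f$, so (1) and (2) are $\E$-linear. The class is the base change of their composite along the algebra homomorphism $r$. It is therefore an isomorphism.\qed

\subsection{Proof of Theorem~\ref{thm:pull}}\label{ssec:pull}
The first claim is Lemma~\ref{lem:easy}\ref{it:inv}.

\subsubsection*{Reduction}
Factor $h$ through its graph $W\to W\times X$. For the projection to $X$, the formula is Theorem~\ref{thm:fun}\ref{it:prod}. Locally, the graph is a composite of inclusions of smooth principal divisors, each of them transversal near $W$. So we may assume that $W=g^{-1}(0)$, where $g:X\to\A^1$ is smooth and $dg$ is nowhere in $C$.

It suffices to prove that $h^!\CC(F)=\epsilon\cdot\CC(h^*F)$ for some $\epsilon\in\End(\un_W)$ independent of $F$ and $C$. Indeed, the case $F=\un$ then gives $\epsilon=1$, by Theorem~\ref{thm:fun}\ref{it:unit}. In particular we need not track units that come from identifying Thom twists.

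\subsubsection*{The class of $h^*F$}
Fix a universal phase $(U,f)$ and put $w=gu_2-gu_1$. Then $(U,w)$ is a phase with $\xi_w=dg$. By Lemma~\ref{lem:supp},
\begin{equation}\label{eq:w}
  s^!(G\otimes\J_w)=0.
\end{equation}
Hence $\coev$ lifts uniquely to the fibre $G_0=G\otimes\un_{\{w=0\}}\vb{-1}$ of $G\to G\otimes\J_w$.

Now $F$ is ULA for $g$, and $\DD F=\DD_gF\vb{1}$. So $G_0$ is the inverse image of $\DD_gF\boxtimes_{\A^1}F$. Under the K\"unneth isomorphisms \eqref{eq:kunneth}, the morphism $G_0\to G$ is the counit for the closed immersion $X\times_{\A^1}X\to X\times X$. The lift of $\coev$ is therefore the coevaluation of $F$ relative to $\A^1$, and $\ev\vb{-1}$ is the relative evaluation. Tensoring with $\eta$ and $\rho$ gives
\[
  \un_{\Delta_U}\xrightarrow{\alpha_0}P_0:=G_0\otimes\J_f\xrightarrow{\beta_0}K_X\vb{-1}|_{\Delta_U}.
\]
Let $(U_W,f)$ be the restriction of the phase to $W\times W$; it is universal. By (U5), the restriction of $(P_0,\alpha_0,\beta_0)$ to $U_W$ is the triple that defines $\CC(h^*F)$.

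\subsubsection*{The class $h^!\CC(F)$}
Consider the phase $(U\times\A^1,f+\lambda w)$, with data $(P_1,\alpha_1,\beta_1,Z_1)$. Since $dg\notin C$, the subset $Z_1=\{\xi_f+\lambda\,dg\in C\}$ is closed in $\Delta_U\times\P^1$. Let $Z_0$ be its image in $\Delta_U$, and let $q$ denote the projection along $\A^1$. By Lemma~\ref{lem:pencil}, $q_!P_1\simeq P_0$ and $q_!\beta_1=\beta_0$. Let $\alpha'$ be the composite
\[
  \un_{Z_0}\to q_!\un_{Z_1}\xrightarrow{q_!\tilde\alpha_1}P_0 .
\]
The projection $\Delta_{U_W}\times\A^1\to\Delta_{U_W}$ is the base change of $T^*X|_W\to T^*W$ along $\xi_f$. So the restriction of $\beta_0\alpha'$ to $U_W$ is $\xi_f^*h^!\CC(F)$.

\subsubsection*{Comparison}
Pull back the objects of Lemma~\ref{lem:pencil} along $(f,w):U\to\A^2$. Lemma~\ref{lem:supp}, applied in both charts of $\P^1$, shows that $\un_{\Delta_U\times\P^1}\to G\otimes\overline\J$ factors through $\un_{Z_1}$. Over $\A^1$ this factorization is $\tilde\alpha_1$. Pushing forward to $U$, we find that the composite
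\[
  \un_{\Delta_U}\to\un_{Z_0}\xrightarrow{\alpha'}P_0\to G\otimes\mathcal R
\]
is $\coev$ tensored with the unit $\un\to\mathcal R$. By the morphism of triangles in Lemma~\ref{lem:pencil}, the same is true of the composite of $e\alpha_0$ with $P_0\to G\otimes\mathcal R$. The cofibre of $P_0\to G\otimes\mathcal R$ is $G\otimes\J_w$. So \eqref{eq:w} shows that $\alpha'$ restricts to $e\alpha_0$ on $\un_{\Delta_U}$.

On $U_W$, uniqueness now gives $\alpha'=e\tilde\alpha_0$. As $\rho e=e(1)\rho$, we obtain $\beta_0\alpha'=e(1)\,\xi_f^*\CC(h^*F)$ there. The element $e(1)$ does not depend on $F$ or $C$.\qed

\section{Proof of Theorem~\ref{thm:saito}}\label{sec:saito}

We use two results over $\bar k$. Let $\Lambda=\Z/\ell^m$, and let $\mathcal F$ be a constructible complex of $\Lambda$-modules of finite Tor-dimension on $X_{\bar k}$. Assume that it is micro-supported on a closed conical subset $C$ of pure dimension $n$. Consider a function $\varphi:X'\to\A^1$ on an \'etale $X_{\bar k}$-scheme such that $d\varphi^{-1}(C)$ is a single closed point $x$. Write $\dimtot\Phi_x(\mathcal F,\varphi)$ for the total dimension of the vanishing cycles. It is unchanged by reduction modulo $\ell$.

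\emph{Saito's theorem} \cite[Thms.~5.9, 5.18]{Sai}. There is a unique $\Z[1/p]$-linear combination of the components of $C$ whose intersection number with $d\varphi$ at $x$ is $-\dimtot\Phi_x(\mathcal F,\varphi)$ for all such $\varphi$. This is the characteristic cycle. It is independent of $C$ and has integer coefficients.

\emph{The Milnor formula of Yang--Zhao} \cite{YZ}. Let $i:X'\times_{\A^1}X'\to X'\times X'$ be the inclusion. Let $\delta^\Delta(A)$ be the cofibre of $i^*A\vb{-1}\to i^!A$. For $G=\DD\mathcal F\boxtimes\mathcal F$, coevaluation and evaluation give
\begin{equation}\label{eq:yz}
  \un_\Delta\to i^!G\to\delta^\Delta(G)\to\delta^\Delta(K_{X'}|_\Delta).
\end{equation}
The restriction of $\delta^\Delta(G)$ to the diagonal is supported at $x$. So \eqref{eq:yz} defines a class with support in $x$, the non-acyclicity class. The formula says that it is the image of $-\dimtot\Phi_x(\mathcal F,\varphi)\in\Lambda=H^0_x(X',K_{X'})$ under $K_{X'}\to\delta^\Delta(K_{X'}|_\Delta)$.

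Take the phase $U=X'\times X'$, $f=\varphi u_2-\varphi u_1$, for which $\xi_f=d\varphi$. By the triangle \eqref{eq:tri}, we have $\delta^\Delta(A)\simeq i^!(A\otimes\J_f)$. Thus \eqref{eq:yz} is $\alpha$ followed by $\ev\otimes\id$, and $\rho$ induces a retraction of $K_{X'}\to\delta^\Delta(K_{X'}|_\Delta)$. Applying this retraction, we get in the \'etale weave
\begin{equation}\label{eq:milnor}
  d\varphi^*\CC(\mathcal F)=c(U,f)=-\dimtot\Phi_x(\mathcal F,\varphi)\quad\text{in }\Z/\ell^m .
\end{equation}

Now let $F\in\SH(X)[1/p]$ be constructible. We may assume that $X$ is affine and, by Theorem~\ref{thm:ss}, choose $C\supseteq\sS(F)$ of pure dimension $n$. \'Etale realization over $\bar k$ with $\Z/\ell^m$-coefficients is a morphism of weaves that preserves constructibility \cite{CD,DG}. Let $F_m$ be the image of $F$. It is micro-supported on $C_{\bar k}$, because a test pair over $\bar k$ descends to a finite extension of $k$. Universal phases remain universal over $\bar k$. So Theorem~\ref{thm:fun}\ref{it:nat} shows that $\CC(F_m)$ is the realization of $\CC(F)$.

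By purity, a class in $H^{2n}_C(T^*X_{\bar k},\Lambda(n))$ is determined by its values at the generic points of $C$. At such a point, realization sends a quadratic form to its rank. Hence $\CC(F_m)$ is the cycle class of $A=\sum_a\rk(q_a)[C_a]_{\bar k}$. By \eqref{eq:milnor},
\[
  (A,d\varphi)_x\equiv-\dimtot\Phi_x(F_1,\varphi)\pmod{\ell^m}
\]
for every $m$. The two sides are therefore equal, and $A$ is Saito's cycle. In particular each $\rk(q_a)$ is an integer.

Suppose that $p$ is odd. The Witt group and the fundamental ideal of a field $K$ of characteristic $p$ are $2$-primary torsion, so inverting $p$ does not change them. Hence an element of $\GW(K)[1/p]$ of integral rank lies in $\GW(K)$, and the vanishing of residues can be checked after inverting $p$. This proves the last claim.\qed

\section{Proof of Theorem~\ref{thm:impure}}\label{sec:impure}

Here $k=\mathbf C$, and $\D$ consists of modules over the mod $2$ motivic cohomology spectrum.

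\begin{lem}\label{lem:M}
There is a dualizable constructible $M\in\D(\P^1)$ with $R\Gamma(\P^1,M)\ne0$ that vanishes on an \'etale neighbourhood of $\infty$.
\end{lem}

\begin{proof}
We use the Koszul objects familiar from permutation modules \cite{BG}. For an \'etale double cover $\pi$, the composite of the unit $\un\to\pi_*\un$ and the trace $\pi_*\un\to\un$ is $2=0$. So the trace factors through the cofibre of the unit. Let $\kappa_\pi$ be the fibre of this factorization. It is dualizable, and it vanishes after pulling back along $\pi$.

Let $\pi_1,\pi_2$ be the double covers of $B=\P^1\smallsetminus\{0,1,2,3\}$ given by the square roots of $t/(t-1)$ and $(t-2)/(t-3)$. Let $N$ be the extension by zero of $\kappa_{\pi_1}\otimes\kappa_{\pi_2}$ to $\P^1$. The cover $\pi_1$ extends to an \'etale cover of $\P^1\smallsetminus\{0,1\}$, and $\pi_2$ to one of $\P^1\smallsetminus\{2,3\}$. The object $N$ vanishes on both. Together with $B$ they form a Nisnevich covering of $\P^1$, so $N$ is dualizable.

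The object $N|_B$ has a filtration with nine graded pieces. Each is a shift of the direct image of $\un$ from a connected finite \'etale $B$-scheme. The weight zero motivic cohomology of such a scheme is $\Z/2$, in degree zero. So $\bigoplus_i\Hom(\un,N|_B[i])$ has odd dimension, and $N\neq0$. Take $M=N^\vee\otimes N$. Its coevaluation is a nonzero global section.
\end{proof}

Let $Y\subseteq\A^2\times\P^1$ be the surface $t_0y=t_1x^2$, with projections $h:Y\to\A^2$ and $t=t_1/t_0:Y\to\P^1$. Put $F=h_*t^*M$. Let $C\subseteq T^*\A^2$ be the union of the zero section and the line spanned by $dy$ at the origin.

We claim that $F$ is micro-supported on $C$. Let $\A^2\leftarrow W\to T$ be $C$-transversal. By (U3) it is enough to show that $M|_{Y\times_{\A^2}W}$ is ULA over $T$, and this can be checked on a Nisnevich covering. Over the \'etale neighbourhood of $\infty$ in Lemma~\ref{lem:M} the object vanishes. Over $t\neq\infty$, the surface $Y$ is the $(x,t)$-plane, $h(x,t)=(x,x^2t)$, and
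\[
  dh^*(a\,dx+b\,dy)=(a+2bxt)\,dx+bx^2\,dt .
\]
So $h_\circ$ of the zero section of this chart lies in $C$. As $t^*M$ is dualizable, Lemma~\ref{lem:easy}\ref{it:dir} applies. This proves the claim.

The fibre of $h$ over the origin is $\P^1$. Over the other points of $\{x=0\}$ it is the point $t=\infty$. So $F|_{x=0}$ is the skyscraper at the origin with value $R\Gamma(\P^1,M)\ne0$. If it were dualizable, (U4) for the coordinate $y$ would give $R\Gamma(\P^1,M)\otimes0^*\J=0$, which is false. Thus $F$ is not dualizable, and $\sS(F)\subseteq C$ is not contained in the zero section. The line spanned by $dy$ is therefore an irreducible component of $\sS(F)$.\qed

\appendix

\section{Universal local acyclicity}\label{app:ula}

For $f:X\to S$ and $F\in\D(X)$, put $\DD_fF=\uHom(F,f^!\un)$. We say that $F$ is \emph{ULA for $f$}, or \emph{over $S$}, if the K\"unneth morphism
\begin{equation}\label{eq:kunneth}
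  \DD_fF\boxtimes_SF\to\uHom(\pr_1^*F,\pr_2^!F)
\end{equation}
on $X\times_SX$ is invertible. The identity of $F$ and the evaluation pairing then give
\[
  \un_\Delta\xrightarrow{\coev}\DD_fF\boxtimes_SF\xrightarrow{\ev}f^!\un|_\Delta .
\]
This is dualizability in the category of cohomological correspondences of Lu--Zheng \cite[\S2]{LZ}, who show that it is the classical notion for constructible \'etale complexes of finite Tor-dimension. It is called suaveness in \cite[\S\S4.4--4.5]{HM}. The following properties are formal; see these references, and \cite{Pre} in the motivic case.

\begin{enumerate}[label=\textup{(U\arabic*)}]
\item ULA objects form a thick subcategory, stable under $\DD_f$ and under tensoring with dualizable objects. They are preserved by base change and by morphisms of weaves. For $f=\id$ they are the dualizable objects.
\item If $f$ is smooth, then $\un$ is ULA for $f$. If $F$ is ULA for $f:X\to S$ and $A\in\D(S)$ is ULA over $T$, then $F\otimes f^*A$ is ULA over $T$.
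\item The property is Nisnevich-local on $X$ and is preserved by proper direct images over $S$. It is reflected by direct images along closed immersions, since these commute with the formation of \eqref{eq:kunneth} and are conservative.
\item If $F$ is ULA for $f$, then $F\otimes f^*(-)\simeq\uHom(\DD_fF,f^!(-))$. Consequently, for an open immersion $j:S_0\to S$ and $A\in\D(S_0)$, the $!$-restriction of $F\otimes f^*j_*A$ to $f^{-1}(S\smallsetminus S_0)$ vanishes.
\item The morphisms $\coev$ and $\ev$ are compatible with base change, \'etale inverse image, morphisms of weaves, external products, and tensoring with dualizable objects. For a proper $h:X\to Y$ over $S$, we have $\DD h_*F\boxtimes h_*F\simeq(h\times h)_*(\DD F\boxtimes F)$. The coevaluation of $h_*F$ is the unit $\un\to h_*\un$ followed by $(h\times h)_*\coev$. Its evaluation is $(h\times h)_*\ev$ followed by the trace of $h$.
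\end{enumerate}

\section{Computations with \texorpdfstring{$j_*(\un)$}{j*(1)}}\label{app:j}

\subsection{On the line}
Localization and relative purity give an exact triangle
\begin{equation}\label{eq:tri}
  \un_{\{0\}}\vb{-1}\to\un\xrightarrow{\eta}\J .
\end{equation}
They also give $\J\boxtimes A\simeq(j\times\id)_*(\un\boxtimes A)$ for any object $A$ on any scheme. By the contraction lemma (see \cite[Apps.~A, B]{Kha}), the $!$-direct image of $\J$ to $\Spec k$ vanishes, and $\E=0^*\J$ is isomorphic to $R\Gamma(\Gm,\un)$ as a commutative algebra. Let $r:\E\to\un$ be evaluation at $1$, and let $\rho:\J\to\un_{\{0\}}$ be its adjoint.

An element $e\in H^0(\Gm,\un)=\Hom(\un,\J)$ acts on $\J$ by multiplication. Since $r$ is an algebra homomorphism, $\rho e=e(1)\rho$.

\subsection{On the plane}
Let $a,b$ be the coordinates of $\A^2$, and put $\J^+=\J(1)[1]$.

\begin{lem}\label{lem:sum}
There are morphisms $\tau:\J\to\J^+$, $\partial:\J^+\to\un_{\{0\}}$ and $m:\J_{a+b}\to\J^+\boxtimes\J^+$ such that $\partial\tau=\rho$ and $m\eta=\tau\eta\boxtimes\tau\eta$, and such that $(\partial\boxtimes\partial)m$ induces $r$ on the stalk at the origin.
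\end{lem}

\begin{proof}
A unit $t$ has a symbol $[t]:\un\to\un(1)[1]$. On $\Gm$ we have $[t][-t]=[-t][t]=0$. In $\SH$ this is \cite[Lem.~3.7]{Mor}, because $H^0(\Gm,\un(2)[2])=K_2^{MW}(k)\oplus K_1^{MW}(k)$ embeds in $K_2^{MW}(k(t))$. It follows in every weave by the universal property of $\SH$ \cite{DG}.

Each of $(1,[t])$ and $(1,[-t])$ gives an isomorphism $\un\oplus\un(-1)[-1]\simeq\E$, and $r[t]=0$. Let $\tau$ be multiplication by $[-t]$. The boundary map of \eqref{eq:tri} gives a morphism $\partial:\J^+\to\un_{\{0\}}$ that sends $[-t]$ to a unit. We rescale it so that $\partial[-t]=1$. On the stalk at $0$, the composite $\partial\tau$ sends $1$ to $1$ and $[t]$ to $0$. So $\partial\tau=\rho$.

The object $\J^+\boxtimes\J^+$ is the $*$-direct image of $\un(2)[2]$ from $\Gm^2$. By \eqref{eq:tri} and purity, the obstruction to extending $\tau\eta\boxtimes\tau\eta$ along $\un\to\J_{a+b}$ is the restriction of $[-a][-b]$ to $\{a+b=0\}\cap\Gm^2$. This is $[-a][a]=0$. Let $m$ be an extension.

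By adjunction, $(\partial\boxtimes\id)m$ corresponds to a morphism $\J\to\J^+$ on the line $\{a=0\}$. Its composite with $\eta$ is $\tau\eta$. A morphism to $\J^+$ is determined by its restriction to $\Gm$, so this morphism is $\tau$. Composing with $\partial$ gives the last claim.
\end{proof}

Let $\overline\J$ be the $*$-direct image of $\un$ from the complement of $\{\mu a+\lambda b=0\}$ in $\A^2\times\P^1$. Let $\mathcal R$ be its direct image on $\A^2$. Let $q:\A^2\times\A^1\to\A^2$ be the projection from the chart $\mu=1$.

\begin{lem}\label{lem:pencil}
Restriction to $\{b=0\}$ gives $q_!\J_{a+\lambda b}\simeq\J_a\otimes\un_{\{b=0\}}\vb{-1}$. For some $e\in H^0(\Gm,\un)$, there is a morphism of exact triangles
\[
\begin{array}{ccccc}
  \un_{\{b=0\}}\vb{-1}&\longrightarrow&\un&\longrightarrow&\J_b\\[2pt]
  \big\downarrow{\scriptstyle e\eta}&&\big\downarrow{\scriptstyle\mathrm{unit}}&&\big\|\\[2pt]
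  \J_a\otimes\un_{\{b=0\}}\vb{-1}&\longrightarrow&\mathcal R&\longrightarrow&\J_b .
\end{array}
\]
\end{lem}

\begin{proof}
Where $b\ne0$, the function $a+\lambda b$ is a coordinate on the fibres of $q$, so $q_!\J_{a+\lambda b}$ vanishes. Over $b=0$ the sheaf $\J_{a+\lambda b}$ is $\J_a$. This proves the first claim.

The divisor $\{\mu a+\lambda b=0\}$ is smooth over $\P^1$. So $\overline\J$ restricts to $\J_{a+\lambda b}$ on the chart $\mu=1$ and to $\J_b$ on $\{\mu=0\}$. The lower row is the direct image of the corresponding localization triangle. The right-hand square commutes. The induced morphism of fibres is an element of $\Hom(\un,\J)=H^0(\Gm,\un)$.
\end{proof}

\begin{thebibliography}{SXY}

\bibitem[Abe]{Abe} T.~Abe, \emph{Ramification theory from homotopical point of view, I}, arXiv:2206.02401.

\bibitem[AS]{AS} A.~Abbes, T.~Saito, \emph{The characteristic class and ramification of an $\ell$-adic \'etale sheaf}, Invent. Math. 168 (2007).

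\bibitem[BG]{BG} P.~Balmer, M.~Gallauer, \emph{The geometry of permutation modules}, Invent. Math. (2025).

\bibitem[Bei]{Bei} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).

\bibitem[CD]{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).

\bibitem[DG]{DG} B.~Drew, M.~Gallauer, \emph{The universal six-functor formalism}, Ann. K-Theory 7 (2022).

\bibitem[DJK]{DJK} F.~D\'eglise, F.~Jin, A.\,A.~Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. 23 (2021).

\bibitem[EK]{EK} E.~Elmanto, A.\,A.~Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem[HM]{HM} C.~Heyer, L.~Mann, \emph{6-functor formalisms and smooth representations}, arXiv:2410.13038.

\bibitem[Hoy]{Hoy} M.~Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).

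\bibitem[JY1]{JY1} F.~Jin, E.~Yang, \emph{K\"unneth formulas for motives and additivity of traces}, Adv. Math. 376 (2021).

\bibitem[JY2]{JY2} F.~Jin, E.~Yang, \emph{The quadratic Artin conductor of a motivic spectrum}, arXiv:2211.10985.

\bibitem[Kh1]{Kha} A.\,A.~Khan, \emph{The derived homogeneous Fourier transform}, arXiv preprint (2023).

\bibitem[Kh2]{Wea} A.\,A.~Khan, \emph{Weaves}, preprint (2023).

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren 292, Springer (1990).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France 131 (2003).

\bibitem[LZ]{LZ} Q.~Lu, W.~Zheng, \emph{Categorical traces and a relative Lefschetz--Verdier formula}, Forum Math. Sigma 10 (2022).

\bibitem[May]{May} J.\,P.~May, \emph{The additivity of traces in triangulated categories}, Adv. Math. 163 (2001).

\bibitem[Mor]{Mor} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer (2012).

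\bibitem[Pre]{Pre} B.~Preis, \emph{Motivic nearby cycles functors, local monodromy and universal local acyclicity}, arXiv:2305.03405.

\bibitem[Sa1]{Sai} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

\bibitem[Sa2]{Sai2} T.~Saito, \emph{Characteristic cycles of constructible sheaves and microlocalization}, arXiv:2607.17026.

\bibitem[SXY]{SXY} T.~Saito, J.~Xiong, E.~Yang, \emph{Singular supports, characteristic cycles, and microlocalization of constructible sheaves}, arXiv:2609.06625.

\bibitem[Wei]{Wei} C.~Weibel, \emph{Homotopy algebraic K-theory}, Contemp. Math. 83 (1989).

\bibitem[YZ]{YZ} E.~Yang, Y.~Zhao, \emph{Cohomological Milnor formula and Saito's conjecture on characteristic classes}, arXiv:2209.11086.

\end{thebibliography}

\end{document}
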